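# Global regularity for the Vlasov–Poisson–Fokker–Planck system in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Vlasov–Poisson–Fokker–Planck system has a unique global solution, for large data, in every bounded $C^{1,1}$ domain. The boundary condition may be specular reflection, prescribed influx, or a mixture of the two. The domain need not be convex, the force may have either sign, and the diffusion coefficients are only measurable and uniformly elliptic. In smooth domains, with either of the two pure boundary conditions, the solution is Hölder continuous up to the boundary. The main estimate is uniform as the diffusion vanishes, so it also gives the propagation of moments for the Vlasov–Poisson system in non-convex domains.

**Keywords.** Kinetic equations. Boundary value problems. Global regularity.

## 1. Introduction

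In this paper we construct global regular solutions, with large data, of a kinetic Fokker–Planck equation with a self-consistent Coulomb force:

$$(\partial_t+v\cdot\nabla_x)f+\nabla_v\cdot\big((E+b)f\big)=\nu\,\nabla_v\cdot(a\nabla_vf)\quad\text{in }(0,\infty)\times\Omega\times\mathbb R^3,\tag{1.1}$$

$$E=-\sigma\nabla_x\phi,\qquad-\Delta_x\phi=\rho:=\int_{\mathbb R^3}f\,dv\ \text{ in }\Omega,\qquad\phi=0\ \text{ on }\partial\Omega,\tag{1.2}$$

$$f(t,x,v)=\alpha(x)f(t,x,Rv)+(1-\alpha(x))\,g(t,x,v)\ \text{ on }\gamma_-,\qquad f|_{t=0}=f_0.\tag{1.3}$$

Here $\Omega\subset\mathbb R^3$ is a bounded open set with a $C^{1,1}$ boundary, $\gamma_-$ is the incoming boundary, and $Rv$ is the mirror image of $v$. The sign is $\sigma=1$ for a plasma and $\sigma=-1$ for gravitation. The function $\alpha:\partial\Omega\to[0,1]$ is measurable. The case $\alpha\equiv1$ is specular reflection, and $\alpha\equiv0$ is the influx condition.

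We assume that $0<\nu\le1$, that $a(t,x,v)$ is a measurable symmetric matrix, that $b(t,x,v)$ is measurable, and that

$$\lambda I\le a\le\Lambda I,\qquad|b|\le\Lambda(1+|v|^2)^{1/2},\qquad|\nabla_v\cdot b|\le\Lambda,$$

with $\lambda>0$. The classical Vlasov–Poisson–Fokker–Planck system corresponds to $a=I$ and $b=-\beta v$. The drift $b$ may also contain bounded external electric and magnetic fields.

The boundary regularity of *linear* kinetic Fokker–Planck equations is now well developed. Silvestre [29] and Zhu [30] extended the interior Hölder estimates for rough coefficients (see [9]) up to the boundary. Sharp exponents for smoother coefficients were found in [17, 18, 26]. The motivation for this theory comes from nonlinear equations, above all the Landau equation. In three dimensions, the nonlinear regularity results that we know in bounded domains are either perturbative, as in [7, 12], or conditional on bounds for macroscopic quantities, as in [24] (see [13] for the Landau equation without boundary).

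For (1.1)–(1.3), the linear theory applies once the field $E$ is known to be bounded. The energy only controls $E$ in $L^{15/4}$. In the whole space, with constant diffusion, global regularity is due to Degond [6] in dimensions one and two and to Bouchut [2] in dimension three. Bouchut's proof uses the explicit fundamental solution, which is lost in the presence of a wall. We close this gap with an estimate that uses neither a fundamental solution nor characteristics.

### 1.1. Notation

Let $n(x)$ be the outer unit normal to $\partial\Omega$. We write $v_n=v\cdot n(x)$, $Rv=v-2v_nn$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. The sets $\gamma_+$, $\gamma_-$ and $\gamma_0$ consist of the points $(t,x,v)$ with $x\in\partial\Omega$ at which $v_n$ is positive, negative and zero. An integral without a domain is taken over $\Omega\times\mathbb R^3$ at a fixed time. For boundary integrals we write

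$$\int_\pm h:=\int_{\partial\Omega}\int_{\{\pm v_n>0\}}h\,|v_n|\,dv\,dS(x).$$

The reflection $R$ exchanges these two measures.

### 1.2. Main results

Fix $k>9/2$. We assume that $f_0,g\ge0$ and that, for every $T>0$,

$$D:=\|f_0\|_{L^\infty}+\|g\|_{L^\infty(\gamma_-\cap\{t<T\})}+\Big(\int\langle v\rangle^{2k}f_0^2+\int_0^T\!\!\int_-\langle v\rangle^{2k}g^2\Big)^{1/2}<\infty.\tag{1.4}$$

No smallness, smoothness or compatibility is required. For example, the assumption on $f_0$ holds for some $k>9/2$ if $f_0\le C\langle v\rangle^{-m}$ with $m>6$.

**Theorem 1.1.** *Assume (1.4). The problem (1.1)–(1.3) has a unique solution for all $t\ge0$, in the sense of Definition 3.1. For every $T>0$,*

$$\sup_{t\le T}\Big(\|f(t)\|_{L^\infty}+\|\langle v\rangle^kf(t)\|_{L^2}\Big)+\|E\|_{C^{1/7}([0,T]\times\overline\Omega)}\le C.\tag{1.5}$$

*The constant $C$ depends on $T$, $D$, $k$, $\lambda$, $\Lambda$ and $\Omega$. It does not depend on $\nu$ or $\alpha$.*

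Specular reflection is the harder case. With the influx condition, a fast particle soon leaves the domain. With a reflecting wall it stays forever, and the wall can focus it again and again.

Our second result combines Theorem 1.1 with the linear theory.

**Theorem 1.2.** *Assume also that $\partial\Omega$ is $C^3$, and that either $\alpha\equiv1$, or $\alpha\equiv0$ and $g$ is Lipschitz on bounded subsets of $\gamma_-$. Then $f$ is Hölder continuous on every compact subset of $(0,\infty)\times\overline\Omega\times\mathbb R^3$. If moreover $a=I$ and $b=-\beta v$, then $(\partial_t+v\cdot\nabla_x)f$, $\nabla_vf$ and $D_v^2f$ are continuous in $(0,\infty)\times\Omega\times\mathbb R^3$, and (1.1) holds there pointwise.*

Smoothness up to the boundary should not be expected, since it fails already for linear equations [17, 26]. Our last result concerns the collisionless system.

**Theorem 1.3.** *Assume (1.4) and let $\nu=0$. The problem (1.1)–(1.3) has a global weak solution that satisfies (1.5). If in addition $f_0,g\le C_0\langle v\rangle^{-m}$ for some $m>3$, then $f\le C_T\langle v\rangle^{-m}$ for $t\le T$. In particular, $\rho$ is bounded on bounded time intervals.*

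For the Vlasov–Poisson–Fokker–Planck system in bounded domains, global weak solutions were constructed by Carrillo [3], and their long-time behavior was studied in [1]. Mischler [22] constructed renormalized solutions for Maxwell's boundary condition. Hwang and Kim [15] treated an interval with absorbing ends. We are not aware of an earlier proof of global uniqueness or regularity for large data in a three-dimensional bounded domain, even for a ball with $a=I$.

For $\nu=0$ in the whole space, global regularity is due to Pfaffelmoser [25] and Schaeffer [28], and to Lions and Perthame [20]. With boundaries, it is known in a half-space [11] and in convex domains [4, 14, 16], under conditions on the data near $\gamma_0$. Those works use convexity to control the characteristics. To our knowledge, Theorem 1.3 is the first propagation of higher moments for large data in general non-convex domains.

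The new ingredient is Proposition 6.1, a virial inequality for pairs of particles. It has several precedents. Multipliers of the form $x\cdot v/|x|$ appear in the moment lemmas of [21], and were applied to Vlasov systems in [8]. Applying a virial multiplier to two particles at once is the idea behind interaction Morawetz estimates [5]. The splitting of the field in Section 7, according to distance and relative velocity, follows [25, 28].

We do not prove uniqueness for $\nu=0$, nor bounds that are uniform in time. We also do not settle diffuse reflection, for which the maximum principle is not available. In that case $g$ is a fixed Maxwellian multiplied by the outgoing mass flux. Theorem 1.1 then gives only a conditional estimate: a solution satisfies (1.5) for as long as the mass flux on the wall stays bounded.

### 1.3. Additional notation

We write $\mathcal T=\partial_t+v\cdot\nabla_x$, $K=E+b$ and $J=\int vf\,dv$. Unless we say otherwise, $C$ denotes a constant with the dependence stated in Theorem 1.1. We fix a smooth, radial, radially nonincreasing function $\zeta$ that equals one in $B_1$ and vanishes outside $B_2$, and we set $\zeta_L=\zeta(\cdot/L)$.

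We use two classical facts about $C^{1,1}$ domains. The first is the $W^{2,q}$ estimate for the Dirichlet problem. The second is the gradient bound for the Green function [10], which gives

$$|E(t,x)|\le C\int_\Omega\frac{\rho(t,y)}{|x-y|^2}\,dy.\tag{1.6}$$

## 2. Traces and the chain rule

Functions in the kinetic energy space need not have traces in $L^2(|v_n|\,dv\,dS\,dt)$; see [23]. This causes no difficulty for bounded solutions. The following lemma is of a standard type (compare [22] and [29, Sections 4 and 5]). We prove it in the form that we need.

**Lemma 2.1.** *Assume that $f$, $\nabla_vf$, $G$ and $S$ belong to $L^2((0,T)\times\Omega\times B_L)$ for every $L$, and that $\mathcal Tf=\nabla_v\cdot G+S$ in the sense of distributions. Then $f\in C([0,T];L^2_{loc}(\Omega\times\mathbb R^3))$ and $f$ has a trace in $L^2_{loc}(\gamma_+\cup\gamma_-)$. For $0\le t_1\le t_2\le T$, $\varphi\in C_c^1(\mathbb R^7)$, and $\Psi\in C^2$ with $\Psi'$ compactly supported,*

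$$\Big[\int\Psi(f)\varphi\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\Big(\int_+-\int_-\Big)\Psi(f)\varphi=\int_{t_1}^{t_2}\!\!\int\Psi(f)\mathcal T\varphi-G\cdot\nabla_v\big(\Psi'(f)\varphi\big)+S\Psi'(f)\varphi.\tag{2.1}$$

*The identity also holds for $\Psi(s)=s$ when the support of $\varphi$ avoids $\gamma_0$ and $\{t_1,t_2\}\times\partial\Omega\times\mathbb R^3$, and this determines the traces. If $f$ takes values in a compact interval, then so do its traces, and (2.1) holds for every $\Psi\in C^2$ and every $\varphi\in C^1_c(\mathbb R^7)$.*

*Proof.* The set $(0,T)\times\Omega$ satisfies an interior cone condition. Near any point of its closure, we can therefore mollify in $(t,x)$ with a kernel supported in a cone, using only interior values of $f$. This operation commutes with $\mathcal T$ and $\nabla_v$. The mollified functions $f_\varepsilon$ are smooth in $(t,x)$ up to the boundary, with values in $H^1_{loc}$ in $v$. They satisfy (2.1), with $G_\varepsilon$ and $S_\varepsilon$, whenever $\Psi''$ is bounded and $\varphi$ is supported in the neighborhood under consideration.

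Apply this identity to $f_\varepsilon-f_\delta$ with $\Psi(s)=s^2$. The right-hand side tends to zero as $\varepsilon,\delta\to0$, uniformly in $t_1,t_2$. First take $\varphi\ge0$ supported near a point of $\gamma_+\cup\gamma_-$, so that $v_n$ has one sign on its support. This shows that the boundary values of $f_\varepsilon$ converge in $L^2_{loc}(\gamma_+\cup\gamma_-)$. Next take $\varphi\ge0$ supported away from $\partial\Omega$ and vanishing at one end of $[0,T]$. This shows convergence in $L^2_{loc}(\Omega\times\mathbb R^3)$, uniformly in time.

We can now pass to the limit for $\Psi(s)=s$ under the stated support condition. In particular, the traces do not depend on the mollification. When $\Psi'$ is compactly supported, $\Psi(f_\varepsilon)$ is bounded and converges locally in measure on $\gamma_\pm$ and on every time slice. Thus (2.1) follows by dominated convergence and a partition of unity. The last statement holds because mollification preserves pointwise bounds. ∎

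For a solution of (1.1) with bounded $E$, we take $G=\nu a\nabla_vf-Kf$ and integrate by parts in $v$. If $\varphi=\varphi(x,v)$, then (2.1) becomes

$$\begin{aligned}\frac d{dt}\int\Psi(f)\varphi+\Big(\int_+-\int_-\Big)\Psi(f)\varphi={}&\int\Psi(f)\,v\cdot\nabla_x\varphi+\big(\Psi(f)K-\nu a\nabla_v\Psi(f)\big)\cdot\nabla_v\varphi\\&-\int\Big(\nu\Psi''(f)\,a\nabla_vf\cdot\nabla_vf+\big(f\Psi'(f)-\Psi(f)\big)\nabla_v\cdot b\Big)\varphi.\end{aligned}\tag{2.2}$$

A source $S$ adds the term $\int S\Psi'(f)\varphi$. We often use a radial weight $\omega(v)$ that is not compactly supported. This always means that we take $\varphi=\omega\zeta_L$ and let $L\to\infty$. Since $|K||\nabla\zeta_L|$ is uniformly bounded and vanishes for $|v|<L$, the cutoff errors disappear when $\omega\Psi(f)$ and $\omega\langle v\rangle^{-1}\nabla_v\Psi(f)$ are integrable.

## 3. The notion of solution

**Definition 3.1.** Let $E\in L^\infty((0,T)\times\Omega)$. A bounded function $f\ge0$ *solves the linear problem* on $[0,T]$ if

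$$\langle v\rangle^kf\in L^\infty_tL^2_{x,v},\qquad\langle v\rangle^k\nabla_vf\in L^2_{t,x,v},$$

equation (1.1) holds in the sense of distributions, and the traces of $f$ satisfy (1.3). It is a *solution of (1.1)–(1.3)* if, in addition, $E$ is given by (1.2).

The field generated by a function in this class is automatically bounded. Indeed, let $Y(t,x)=1+\int\langle v\rangle^{2k}f^2\,dv$. Split the velocity integrals at $|v|=Y^{1/12}$ and use $k\geq 9/2$. We get

$$\rho\le C'Y^{1/4},\qquad\int\langle v\rangle^4f^2\,dv\le C'Y^{7/12},\qquad|J|\le C'Y^{1/2},\tag{3.1}$$

where $C'$ depends on $k$ and $\|f\|_{L^\infty}$. So $\rho\in L^\infty_tL^4_x$, and $E\in L^\infty_tC^{1/4}_x$.

Let $\Psi$ be convex, and let $\omega\ge0$ be radial and compactly supported. The boundary condition and Jensen's inequality give

$$\Big(\int_+-\int_-\Big)\Psi(f)\omega\ge\int_+(1-\alpha)\Psi(f)\omega-\int_-(1-\alpha)\Psi(g)\omega.\tag{3.2}$$

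Suppose that $\omega>0$ is radial and $|\nabla\omega|\le2k\,\omega/\langle v\rangle$. From (2.2) and (3.2) with $\Psi(s)=s^2$, and Young's inequality, we obtain

$$\frac d{dt}\int f^2\omega+\nu\lambda\int|\nabla_vf|^2\omega+\int_+(1-\alpha)f^2\omega\le C_1\int f^2\omega+\int|E||\nabla\omega|f^2+\int_-g^2\omega,\tag{3.3}$$

provided that $f^2\omega$ and $|\nabla_vf|^2\omega$ are integrable. The constant $C_1$ depends only on $k,\lambda,\Lambda$.

### 3.1. The linear problem

**Lemma 3.2.** *For every bounded $E$, the linear problem has a unique solution. It satisfies*

$$0\le f\le De^{\Lambda t},\qquad\int\langle v\rangle^{2k}f(t)^2\le D^2e^{(C_1+2k\|E\|_{L^\infty})t}.\tag{3.4}$$

*If $f_1,f_2$ are the solutions with the same data and fields $E_1,E_2$, then*

$$\|\langle v\rangle^2(f_1-f_2)(t)\|_{L^2}^2\le C'\int_0^t\|E_1-E_2\|_{L^6(\Omega)}^2\,ds,\tag{3.5}$$

*where $C'$ is also allowed to depend on $\nu$, $\|E_1\|_{L^\infty}$ and $\|E_2\|_{L^\infty}$.*

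*Proof.* We first solve the influx problem, with boundary data $h$ such that $0\le h\le De^{\Lambda t}$ and $\int_0^T\!\int_-h^2<\infty$. The function $\tilde f=e^{-\Lambda t}f$ should satisfy

$$\int_0^T\!\!\int-\tilde f\,\mathcal T\varphi+\Lambda\tilde f\varphi+(\nu a\nabla_v\tilde f-K\tilde f)\cdot\nabla_v\varphi=\int f_0\varphi(0)+\int_0^T\!\!\int_-e^{-\Lambda t}h\varphi$$

for every $\varphi\in C_c^1$ that vanishes on $\gamma_+$ and at $t=T$. For $\tilde f=\varphi$, the left-hand side is at least

$$\frac12\int\varphi(0)^2+\frac12\int_0^T\!\!\int_-\varphi^2+\int_0^T\!\!\int\frac\Lambda2\varphi^2+\nu\lambda|\nabla_v\varphi|^2.$$

The right-hand side is continuous for the norm defined by this expression. Lions' version of the Lax–Milgram theorem [19, Chapter III] gives a solution $\tilde f\in L^2_{t,x}H^1_v$. By Lemma 2.1, $f$ has traces $f_0$ at $t=0$ and $h$ on $\gamma_-$.

Let $\Psi\ge0$ be a convex $C^2$ function with bounded second derivative that vanishes exactly on $[0,D]$. Let $\Psi_M$ be the primitive of $\Psi'(s)\zeta(|s|/M)$ that vanishes at zero. We apply (2.2) to $\tilde f$, with $\Psi_M$, $\varphi=\zeta_L$ and $S=-\Lambda\tilde f$. The initial and incoming terms vanish, and the outgoing term is nonnegative. Let $M,L\to\infty$. Since $s\Psi'(s)\ge0$ and $\Lambda+\nabla_v\cdot b\ge0$, we get

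$$\int\Psi(\tilde f(t))\le\Lambda\int_0^t\!\!\int\Psi(\tilde f).$$

Hence $0\le f\le De^{\Lambda t}$. The same argument, applied to differences, shows that the solution increases with $h$. Also, (3.3) with $\alpha=0$ and $\omega=1$ shows that $\int_0^T\!\int_+f^2<\infty$.

For general $\alpha$, let $f^{(0)}=0$, and let $f^{(i+1)}$ solve the influx problem with $h=\alpha f^{(i)}(Rv)+(1-\alpha)g$. This sequence is increasing and bounded by $De^{\Lambda t}$. By monotonicity, $f^{(i)}\le\alpha f^{(i)}(Rv)+(1-\alpha)g$ on $\gamma_-$. So $f^{(i)}$ satisfies (3.2) with $\Psi(s)=s^2$, and therefore (3.3). We use the bounded weight $\omega=\langle v\rangle^{2k}\langle v/M\rangle^{-2k}$, apply Gronwall's lemma, and let $M\to\infty$. This gives (3.4) for $f^{(i)}$ and a bound for $\langle v\rangle^k\nabla_vf^{(i)}$ in $L^2$ that is uniform in $i$. The functions and their traces converge monotonically, and the gradients converge weakly. Passing to the limit in (2.1) with $\Psi(s)=s$, we obtain a solution.

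Finally, $f_1-f_2$ solves (1.1) with the field $E_1$, zero data, and the extra source $-\nabla_v\cdot((E_1-E_2)f_2)$. We repeat the derivation of (3.3) with $\omega=\langle v\rangle^4$. After Young's inequality, the source contributes at most

$$C'\int\langle v\rangle^4(f_1-f_2)^2+C'\|E_1-E_2\|_{L^6}^2\Big\|\int\langle v\rangle^4f_2^2\,dv\Big\|_{L^{3/2}_x}.$$

The last norm is bounded by (3.1). Gronwall's lemma gives (3.5). The case $E_1=E_2$ gives uniqueness. ∎

### 3.2. Short-time existence

**Lemma 3.3.** *The problem (1.1)–(1.3) has a solution on some interval $[0,\tau]$, where $\tau>0$ depends only on $D,\nu,k,\lambda,\Lambda,\Omega$. Solutions are unique on any interval.*

*Proof.* Given $E$, let $f$ solve the linear problem, and let $\mathcal FE$ be the field generated by $f$. By (3.1) and (3.4), there is an $A$ such that $\mathcal F$ maps $\{\|E\|_{L^\infty((0,\tau)\times\Omega)}\le A\}$ into itself for small $\tau$. This set is closed in $L^\infty_tL^6_x$. At each time,

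$$\|\mathcal FE_1-\mathcal FE_2\|_{L^6}\le C\|\rho_1-\rho_2\|_{L^2}\le C\|\langle v\rangle^2(f_1-f_2)\|_{L^2}.$$

By (3.5), $\mathcal F$ is a contraction when $\tau$ is small. The same two inequalities and Gronwall's lemma give uniqueness. ∎

## 4. Energy estimates

In Sections 4–7, $f$ is a solution of (1.1)–(1.3) on $[0,T]$. We already know that $f\le C$. Since $a$ is rough, we cannot integrate by parts twice in the energy identity, so we combine it with the entropy dissipation.

**Lemma 4.1.** *We have*

$$\sup_{t\le T}\Big(\int\langle v\rangle^2f+\|\rho\|_{L^{5/3}}+\int|E|f\Big)+\int_0^T\!\Big(\nu\int|\nabla_vf|+\int_+(1-\alpha)\langle v\rangle^2f+\int_-\langle v\rangle^2g\Big)\le C.$$

*Moreover, $\|\partial_tE\|_{L^2(\Omega)}\le\|J\|_{L^2(\Omega)}$ for almost every $t$.*

*Proof.* Since $k>4$, the Cauchy–Schwarz inequality bounds $\int\langle v\rangle^2f_0$ and $\int_0^T\!\int_-\langle v\rangle^2g$ by $C$. It also shows that $\langle v\rangle^2f$ and $\langle v\rangle\nabla_vf$ are integrable. Taking $\Psi(s)=s$ and $\omega=1$ in (2.2) and (3.2), we get $\int f\le C$. Set

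$$M(t)=\int\langle v\rangle^2f,\qquad O(t)=\int_0^t\!\!\int_+(1-\alpha)\langle v\rangle^2f,\qquad I(t)=\nu\lambda\int_0^t\!\!\int\frac{|\nabla_vf|^2}f,$$

where the last integrand is zero on $\{f=0\}$. Because $f\le C$, the usual splitting of the velocity integral gives $\|\rho\|_{L^{5/3}}^{5/3}\le CM$. Hence

$$\|\nabla\phi\|_{L^2}^2\le C\|\rho\|_{L^{6/5}}^2\le C\|\rho\|_{L^1}^{7/6}\|\rho\|_{L^{5/3}}^{5/6}\le CM^{1/2}.\tag{4.1}$$

We have $\partial_t\rho+\nabla_x\cdot J=0$ in $\Omega$, with $J\in L^\infty_tL^2_x$. Therefore $\int_\Omega\nabla\partial_t\phi\cdot\nabla\eta=\int_\Omega J\cdot\nabla\eta$ for all $\eta\in H^1_0(\Omega)$. This proves the bound for $\partial_tE$. It also gives $2\int_\Omega J\cdot E=-\sigma\frac d{dt}\|\nabla\phi\|_{L^2}^2$. Taking $\Psi(s)=s$ and $\omega=\langle v\rangle^2$, and using (4.1), we find

$$M(t)+O(t)\le C+CM(t)^{1/2}+C\int_0^tM+C\nu\int_0^t\!\!\int\langle v\rangle|\nabla_vf|.\tag{4.2}$$

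For $0<\delta<1$, let $\Psi_\delta(s)=\int_0^s(1+\log(r+\delta))\,dr$. On the range of $f$ and $g$, we have $|\Psi_\delta(s)|\le C_\delta s$, $0\le s\Psi_\delta'-\Psi_\delta\le s$, and

$$Cs\ge\Psi_\delta(s)\ge s\log s\ge-\tfrac12\langle v\rangle^2s-e^{-\langle v\rangle^2/2}.$$

Use $\Psi_\delta$ and $\omega=1$ in (2.2) and (3.2), and let $\delta\to0$. Since $\Psi_\delta''(s)=1/(s+\delta)$, the result is

$$I(t)\le C+\tfrac12\big(M(t)+O(t)\big).$$

The last term in (4.2) is at most $\frac12I(t)+C\int_0^tM$. Gronwall's lemma now bounds $M$, $O$ and $I$. Finally, $2|\nabla_vf|\le|\nabla_vf|^2/f+f$, and

$$\int|E|f\le\|E\|_{L^{5/2}}\|\rho\|_{L^{5/3}}\le C\|\rho\|_{L^{5/3}}^2.\qquad∎$$

We next introduce the quantity that we need to control. For $0\le\ell\le2k$, let

$$X_\ell=\sup_{t\le T}\int\langle v\rangle^\ell f^2+\int_0^T\!\Big(\nu\int\langle v\rangle^\ell|\nabla_vf|^2+\int_+(1-\alpha)\langle v\rangle^\ell f^2\Big),\qquad P=(1+X_{2k})^{1/(2k)}.$$

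One can think of $P$ as the largest relevant speed. By (3.3) and Gronwall's lemma, $P$ is finite, $X_0\le C$, and

$$P^{2k}\le C+C\int_0^T\!\!\int|E|\,\langle v\rangle^{2k-1}f^2.\tag{4.3}$$

Hölder's inequality, applied to each of the three terms in $X_\ell$, gives

$$X_\ell\le CP^\ell\qquad\text{for }0\le\ell\le2k.\tag{4.4}$$

**Lemma 4.2.** *For $U\ge1$, $t\le T$ and $x\in\Omega$,*

$$\int_\Omega\int_{\{|w|\ge U\}}\frac{f(t,y,w)}{|x-y|^2}\,dw\,dy\le CU^{2-2k/3}P^{2k/3}.\tag{4.5}$$

*Moreover, $|E|\le CP^2$.*

*Proof.* Let $\rho_W=\int_{\{W\le|w|\le2W\}}f\,dw$. Then $\rho_W\le CW^3$ and $\|\rho_W\|_{L^2}\le CW^{3/2-k}P^k$. Splitting at $|x-y|=r$ and optimizing in $r$, we get

$$\int_\Omega\frac{\rho_W(y)}{|x-y|^2}\,dy\le C\inf_{r>0}\big(rW^3+r^{-1/2}W^{3/2-k}P^k\big)\le CW^{2-2k/3}P^{2k/3}.$$

Summing over $W=U,2U,4U,\dots$ proves (4.5), since $k>3$.

The density of the particles with $|w|\le U$ is bounded by $CU^3$ pointwise and by $C$ in $L^{5/3}$. Their contribution to (1.6) is at most $C\inf_{r>0}(rU^3+r^{-4/5})\le CU^{4/3}$. Taking $U=P^{3/2}$, we obtain $|E|\le C(P^2+P^{3-k/3})\le CP^2$. ∎

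To close (4.3) we would need $|E|$ to be much smaller than $P$. We will show that this is true on average.

## 5. The momentum exchanged with the wall

We need to control everything that makes a particle deviate from a straight line. A particle may hit the wall arbitrarily often, but each reflection changes its velocity by only $2v_n$. The total of these changes is the pressure on the wall, and the pressure can be estimated.

For $j=1,2$ and $\varphi\in C^1_c(\mathbb R^6)$, write (2.2) with $\Psi(s)=s^j$ in the form

$$\frac d{dt}\int f^j\varphi=\int f^j\,v\cdot\nabla_x\varphi+\mathcal R_j(t)[\varphi].\tag{5.1}$$

The functional $\mathcal R_j$ collects all the other terms, including those on the boundary. Define

$$\|\varphi\|_m=\sup\big(\langle v\rangle^{-m}|\varphi|+\langle v\rangle^{1-m}|\nabla_v\varphi|\big).$$

This norm contains no derivative in $x$. We set

$$m_1=1,\qquad B_1=1,\qquad m_2=2k-2,\qquad B_2=P^{2k-1}.$$

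**Lemma 5.1.** *For $j=1,2$, there is a function $r_j\ge0$ with $\int_0^Tr_j\le CB_j$ such that, for almost every $t$ and every $\varphi$,*

$$|\mathcal R_j(t)[\varphi]|\le r_j(t)\,\|\varphi\|_{m_j}.$$

*Proof.* On $\gamma_-$, the boundary condition implies

$$|f^j(v)-\alpha f^j(Rv)|\le2(1-\alpha)\big(f^j(Rv)+g^j(v)\big).$$

Changing variables by $R$ in the incoming integral, we can write

$$\mathcal R_j[\varphi]=-\int_+\alpha f^j\big(\varphi(x,v)-\varphi(x,Rv)\big)+\mathcal R_j'[\varphi],\qquad|\mathcal R_j'[\varphi]|\le r_j'\,\|\varphi\|_{m_j},\tag{5.2}$$

where

$$r_1'=C\int\big(|E|f+\langle v\rangle f+\nu|\nabla_vf|\big)+C\int_+(1-\alpha)\langle v\rangle f+C\int_-\langle v\rangle g,$$

$$r_2'=C\int\Big(|E|\langle v\rangle^{2k-3}f^2+\langle v\rangle^{2k-2}\big(f^2+\nu|\nabla_vf|^2\big)\Big)+C\int_+(1-\alpha)\langle v\rangle^{2k-2}f^2+C\int_-\langle v\rangle^{2k-2}g^2.$$

Lemma 4.1 gives $\int_0^Tr_1'\le C$. The bound $|E|\le CP^2$ and (4.4) give $\int_0^Tr_2'\le CP^{2k-1}$.

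It remains to estimate the reflection term. Let $N$ be a smooth vector field with $N\cdot n\ge1/2$ on $\partial\Omega$. Write $m=m_j$, and use in (5.1) the classical multiplier

$$\varphi=\zeta_L(v)\langle v\rangle^{m-1}\,v\cdot N(x).$$

It satisfies $\|\varphi\|_m\le C$ and $|\varphi|+|v\cdot\nabla_x\varphi|\le C\langle v\rangle^{m+1}$, uniformly in $L\geq 1$. On $\gamma_+$ we have

$$\varphi(x,v)-\varphi(x,Rv)=2\zeta_L\langle v\rangle^{m-1}v_n\,N\cdot n\ge\zeta_L\langle v\rangle^{m-1}v_n.$$

Integrate in time and let $L\to\infty$. By Lemma 4.1 for $j=1$, and by (4.4) for $j=2$,

$$\int_0^T\!\!\int_+\alpha f^j\langle v\rangle^{m-1}v_n\le C\sup_{t\le T}\int\langle v\rangle^{m+1}f^j+C\int_0^Tr_j'\le CB_j.$$

Now let $\varphi$ be arbitrary. The segment from $v$ to $Rv$ has length $2v_n$ and lies in the closed ball of radius $|v|$. Since $m\ge1$,

$$|\varphi(x,v)-\varphi(x,Rv)|\le2v_n\langle v\rangle^{m-1}\|\varphi\|_m.$$

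The lemma follows with $r_j=r_j'+2\int_+\alpha f^j\langle v\rangle^{m-1}v_n$. ∎

## 6. A virial inequality for pairs of particles

Two particles with a large relative velocity stay close only for a short time. To meet again, one of them has to change its velocity, and Lemma 5.1 limits how much this can happen. The next proposition makes this precise.

**Proposition 6.1.** *For every $p\ge1$ and $\varepsilon>0$,*

$$\int_0^T\!\!\iint_{\{|w|\ge p,\ |v-w|\ge p\}}\frac{\langle v\rangle^{2k-1}f(t,x,v)^2\,f(t,y,w)}{(|x-y|+\varepsilon)^2}\,dx\,dv\,dy\,dw\,dt\le C\,\frac{P^{2k-1}}{\varepsilon p^2}.$$

*Proof.* Write $z=x-y$, $u=v-w$ and $\langle u\rangle_p=(p^2+|u|^2)^{1/2}$. Define

$$\psi(z,u)=\frac{z\cdot u}{\varepsilon\,(\varepsilon+|z|)\,\langle u\rangle_p^2},\qquad\chi(w)=\frac{|w|^2}{\langle w\rangle_p^2},\qquad\Phi(x,v,y,w)=\langle v\rangle^{2k-1}\chi(w)\,\psi(z,u).$$

These functions are $C^1$.

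*The transport term.* We compute

$$u\cdot\nabla_z\frac{z\cdot u}{\varepsilon+|z|}=\frac{|u|^2}{\varepsilon+|z|}-\frac{(z\cdot u)^2}{|z|(\varepsilon+|z|)^2}\ge\frac{\varepsilon|u|^2}{(\varepsilon+|z|)^2}.$$

Therefore

$$(v\cdot\nabla_x+w\cdot\nabla_y)\Phi\ge\frac{\langle v\rangle^{2k-1}}{4(|x-y|+\varepsilon)^2}\,\mathbf 1_{\{|w|\ge p,\ |v-w|\ge p\}}.\tag{6.1}$$

*The norms of $\Phi$.* We have

$$|\psi|\le\frac1{\varepsilon\langle u\rangle_p},\qquad|\nabla_u\psi|\le\frac3{\varepsilon\langle u\rangle_p^2},\qquad\sqrt\chi\le\min\Big(1,\frac{|w|}p\Big),\qquad|\nabla\chi|\le\frac2p.$$

Since $\langle u\rangle_p\ge p$, it follows that, as a function of $(y,w)$,

$$\|\Phi(x,v,\cdot,\cdot)\|_1\le\frac{C\langle v\rangle^{2k-1}}{\varepsilon p^2}.\tag{6.2}$$

For the other variables, we use $v=u+w$ and $p\geq1$ to get $p\langle v\rangle\le\sqrt2\,\langle u\rangle_p\langle w\rangle_p$. Equivalently,

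$$\frac1{\langle u\rangle_p\langle w\rangle_p}\le\frac{\sqrt2}{p\langle v\rangle},\qquad\text{so that}\qquad\frac{\sqrt\chi}{\langle u\rangle_p}\le\frac{\sqrt2\,|w|}{p\langle v\rangle}.$$

Hence $\chi|\psi|\le C|w|^2/(\varepsilon p^2\langle v\rangle)$ and $\chi|\nabla_u\psi|\le C|w|^2/(\varepsilon p^2\langle v\rangle^2)$. As a function of $(x,v)$,

$$\|\Phi(\cdot,\cdot,y,w)\|_{2k-2}\le\frac{C|w|^2}{\varepsilon p^2}.\tag{6.3}$$

*The identity for two particles.* Let $\Phi_L=\Phi\,\zeta_L(v)\zeta_L(w)$, with $L\ge1$. This function satisfies (6.2) and (6.3) uniformly in $L$. It satisfies (6.1) with the extra factor $\zeta_L(v)\zeta_L(w)$ on the right. Write $f_*=f(t,y,w)$. We claim that

$$\begin{aligned}\frac d{dt}\iint f^2f_*\Phi_L={}&\iint f^2f_*\,(v\cdot\nabla_x+w\cdot\nabla_y)\Phi_L\\&+\int f_*\,\mathcal R_2\big[\Phi_L(\cdot,\cdot,y,w)\big]\,dy\,dw+\int f^2\,\mathcal R_1\big[\Phi_L(x,v,\cdot,\cdot)\big]\,dx\,dv.\end{aligned}\tag{6.4}$$

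For a test function of the form $\varphi_1(x,v)\varphi_2(y,w)$, this is (5.1) and the product rule for absolutely continuous functions of $t$. Finite sums of such products, with velocity supports in a fixed ball, approximate $\Phi_L$ in $C^1$ for $x,y\in\overline\Omega$. By Lemma 5.1, the time integral of (6.4) passes to this limit. This proves the claim.

We integrate (6.4) over $[0,T]$. By Lemma 5.1, (6.2) and (6.3), the last two terms contribute at most

$$\frac C{\varepsilon p^2}\Big(\sup_t\int|w|^2f_*\cdot\int_0^Tr_2+\sup_t\int\langle v\rangle^{2k-1}f^2\cdot\int_0^Tr_1\Big)\le C\,\frac{P^{2k-1}}{\varepsilon p^2}.$$

Here we used Lemma 4.1 and (4.4). By (6.2), the values of $\iint f^2f_*\Phi_L$ at $t=0$ and $t=T$ obey the same bound. We apply (6.1) to the remaining term and let $L\to\infty$. ∎

## 7. The upper bound for the moments

*Proof of Theorem 1.1.* Let $f$ be a solution on $[0,T]$. By (1.6) and (4.3),

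$$P^{2k}\le C+C\int_0^T\!\!\iint\frac{\langle v\rangle^{2k-1}f(t,x,v)^2\,f(t,y,w)}{|x-y|^2}.\tag{7.1}$$

We split this integral according to the size of

$$\mu=\min(|w|,|v-w|).$$

For fixed $v$, the set $\{w:\mu\le2p\}$ has measure at most $Cp^3$. We also recall that $f\le C$ and that $\int\langle v\rangle^{2k-1}f^2\le CP^{2k-1}$. Let $U\ge1$ be a parameter.

The region $\mu\le1$ contributes at most $CP^{2k-1}$, because $\int_\Omega|x-y|^{-2}dy\le C$.

Next, let $p=2^i$ with $1\le p\le U$, and consider the region $p\le\mu\le2p$. The part where $|x-y|\le\varepsilon$ contributes at most $C\varepsilon p^3P^{2k-1}$. Where $|x-y|>\varepsilon$, we have $|x-y|^{-2}\le4(|x-y|+\varepsilon)^{-2}$, and Proposition 6.1 applies. With $\varepsilon=p^{-5/2}$, the two parts add up to at most

$$CP^{2k-1}\Big(\varepsilon p^3+\frac1{\varepsilon p^2}\Big)\le CP^{2k-1}p^{1/2}.$$

The sum over these values of $p$ is at most $CP^{2k-1}U^{1/2}$.

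In the remaining region we have $|w|\ge\mu\ge U$, and we use (4.5). Altogether,

$$P^{2k}\le CP^{2k-1}\big(U^{1/2}+U^{2-2k/3}P^{2k/3}\big).$$

Since $k>9/2$, we can choose $\theta$ such that

$$\frac{2k-3}{2k-6}<\theta<2.$$

Take $U=P^\theta$. Both terms in the parentheses are then powers of $P$ with exponent less than one. Thus $P\le CP^{1-\delta}$ for some $\delta=\delta(k)>0$. Since $P$ is finite, we conclude that $P\le C$.

Together with (3.4), this bounds the first two terms of (1.5). By (3.1) and Lemma 4.1, $E$ is bounded in $L^\infty_tC^{1/4}_x$ and $\partial_tE$ is bounded in $L^\infty_tL^2_x$. The interpolation inequality

$$\|h\|_{L^\infty(\Omega)}\le C\|h\|_{L^2}^{1/7}\|h\|_{C^{1/4}}^{6/7},$$

applied to $h=E(t)-E(s)$, completes the proof of (1.5).

The constants remain bounded when $T$ ranges over a bounded interval. Lemma 3.3 therefore lets us extend the solution by time steps of a fixed length until we reach any given time. The solution is global, and it is unique by the same lemma. ∎

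## 8. Hölder continuity

We use the following linear result. Let $f$ be a bounded weak solution of

$$\mathcal Tf-\nabla_v\cdot(A\nabla_vf)=-B\cdot\nabla_vf+S,$$

where $A$ is measurable and uniformly elliptic, and $B$ and $S$ are bounded on bounded sets. Then $f$ is locally Hölder continuous in the interior [9]. In a $C^3$ domain, it is also locally Hölder continuous up to the spatial boundary for $t>0$, provided that it satisfies either the specular reflection condition or the influx condition with Lipschitz data. See [29, Theorems 1.2 and 3.3] and [30].

*Proof of Theorem 1.2.* Our solution satisfies this equation with $A=\nu a$, $B=E+b$ and $S=-(\nabla_v\cdot b)f$. By Theorem 1.1, $B$ and $S$ are bounded on bounded sets. The weak formulations of the two boundary conditions used in [29] follow from (2.1) with $\Psi(s)=s$. This proves the first statement.

If $a=I$ and $b=-\beta v$, then

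$$(\mathcal T-\nu\Delta_v)f=-K\cdot\nabla_vf+3\beta f=:h.$$

We use the classical interior estimates for Kolmogorov's operator, whose homogeneous dimension here is $14$ (see [27]):

- If $h\in L^q_{loc}$ with $1<q<\infty$, then $\nabla_vf\in L^{q_*}_{loc}$ for every finite $q_*\geq1$ with $1/q_*>1/q-1/14$.
- If $h\in L^q_{loc}$ with $q>14$, then $f$ and $\nabla_vf$ are locally Hölder continuous.
- If $h$ is locally Hölder continuous, then so are $\mathcal Tf$ and $D_v^2f$.

We start from $q=2$. Since $K$ is locally bounded, finitely many steps show that $\nabla_vf$ is locally Hölder continuous. By (1.5), $K$ is locally Hölder continuous, and hence so is $h$. The third estimate finishes the proof. ∎

## 9. Vanishing diffusion

Once the field is bounded, pointwise decay follows from a barrier.

**Lemma 9.1.** *Let $a=I$. Assume (1.4), and assume that $f_0,g\le C_0\langle v\rangle^{-m}$ with $m>3$. Then $f\le C_0e^{C_2t}\langle v\rangle^{-m}$ on $[0,T]$, where $C_2$ does not depend on $\nu$.*

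*Proof.* Let $\bar f=C_0e^{C_2t}\langle v\rangle^{-m}$. By (1.5), we can choose $C_2\geq0$, independently of $\nu$, so that

$$\mathcal T\bar f+\nabla_v\cdot(K\bar f)-\nu\Delta_v\bar f\ge0.$$

Then $h=f-\bar f$ solves (1.1) with a source $S\le0$. Since $\bar f$ is radial, $h$ satisfies (1.3) with the nonpositive data $g-\bar f$ and $f_0-\bar f(0)$. We apply (2.2) and (3.2) with $\Psi(s)=s_+^3$ and $\omega=1$. This gives $\frac d{dt}\int h_+^3\le2\Lambda\int h_+^3$, so $h\le0$. ∎

For $\nu=0$, a weak solution is a function $f$, together with boundary values satisfying (1.3), both bounded on bounded time intervals, such that

$$\int_0^\infty\!\!\int f\,\big(\mathcal T\varphi+K\cdot\nabla_v\varphi\big)+\int f_0\varphi(0)=\int_0^\infty\!\Big(\int_+-\int_-\Big)f\varphi\tag{9.1}$$

for all $\varphi\in C_c^1(\mathbb R^7)$, with $E$ given by (1.2).

*Proof of Theorem 1.3.* Let $f^\nu$ be the solution of Theorem 1.1 with $a=I$. Along a sequence $\nu\to0$, the functions $f^\nu$ and their boundary values converge weakly-$*$ in $L^\infty$ on every bounded time interval. By (1.5), we may also assume that the fields $E^\nu$ converge uniformly on $[0,T]\times\overline\Omega$ for every $T$.

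The weighted bound in (1.5) implies that the densities $\rho^\nu$ converge weakly to the density of the limit. Both (1.2) and the boundary condition are linear, so they pass to the limit. The product $E^\nu f^\nu$ converges weakly, because $E^\nu$ converges uniformly. The function $f^\nu$ satisfies (9.1) up to the term $\nu\int_0^\infty\!\int\nabla_vf^\nu\cdot\nabla_v\varphi$, which is $O(\sqrt\nu)$ since $X_0\le C$. Thus the limit is a weak solution. It inherits (1.5) and the bound of Lemma 9.1. ∎
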